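\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\phi}{\varphi}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
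\newtheorem*{secondtheorem}{Second Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\title[The classification of wild hypersurfaces]{The classification of wild hypersurfaces, and a conjecture of Drozd, Greuel and Kashuba}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic zero, every complete hypersurface singularity outside the series $A$, $D$, $E$, $T$ and their limits has wild Cohen--Macaulay type. So does every normal surface singularity that is not log canonical, and every complete Cohen--Macaulay local algebra whose singular locus has dimension at least $2$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $R$ be a complete Cohen--Macaulay (CM) local algebra over a field $k$, with residue field $k$. One says that $R$ has \emph{wild CM type} when a classification of its maximal Cohen--Macaulay (MCM) modules would contain a classification of the modules over every finite-dimensional algebra; the definition is recalled in \S\ref{s:wild}. Our aim is to decide which hypersurfaces are wild. The starting point is the following result.

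\begin{theorem*}[Crabbe--Leuschke \cite{CL}; Bondarenko \cite{Bo} for $d=2$]
If $k$ is infinite, $d\geq2$ and $f\neq0$ has order at least $4$, then $k[\![x_0,\dots,x_d]\!]/(f)$ has wild CM type.
\end{theorem*}

On the other side stand the series below. Infinite subscripts are allowed, and an infinite power is read as zero.
\begin{align*}
(A_n)&\quad x^{n+1}, && 1\leq n\leq\infty;\\
(D_n)&\quad x^2y+y^{n-1}, && 4\leq n\leq\infty;\\
(E_6),(E_7),(E_8)&\quad x^3+y^4,\quad x^3+xy^3,\quad x^3+y^5;\\
(T_{pq})&\quad x^p+y^q+\lambda x^2y^2, && 1/p+1/q\leq1/2;\\
(T_{pqr})&\quad x^p+y^q+z^r+\lambda xyz, && 3\leq p,q,r\leq\infty.
\end{align*}
Here $\lambda=1$, except for $T_{44}$, $T_{36}$ and $T_{333}$, where $\lambda$ is any scalar giving an isolated singularity. We say that a hypersurface is \emph{on the list} if it can be defined by one of these polynomials plus the sum of the squares of the remaining variables. Over an algebraically closed field of characteristic zero, types $A$, $D$, $E$ have finite or countable CM type \cite{Kn,BGS}, and types $T$ are tame, by \cite{Kahn,DG,DGK,BD} together with \cite{Kn}.

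Drozd, Greuel and Kashuba \cite{DGK} conjectured that three classes of CM singularities in characteristic zero are wild: the hypersurfaces that are neither simple nor of type $T$, the normal surface singularities that are not log canonical, and the singularities whose singular locus has dimension greater than $1$. We prove all three statements. The first extends to non-isolated singularities once the infinite subscripts are admitted.

\begin{maintheorem}
Let $k$ be algebraically closed of characteristic zero, and let $f\in k[\![x_0,\dots,x_d]\!]$ be non-zero of order at least $2$. Then $k[\![x_0,\dots,x_d]\!]/(f)$ either is on the list or has wild CM type.
\end{maintheorem}

\begin{secondtheorem}
Let $k$ be algebraically closed of characteristic zero. Then $R$ has wild CM type if
\begin{enumerate}
\item[(i)] the singular locus of $R$ has dimension at least $2$, or
\item[(ii)] $R$ is a normal surface singularity that is not log canonical.
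\end{enumerate}
\end{secondtheorem}

The list cannot be shortened (Remark~\ref{r:sharp}). Log canonical surface singularities are finite or tame \cite{DGK}, so (ii) completes the trichotomy for normal surfaces. Our wildness criterion for hypersurfaces (Theorem~\ref{t:main}) holds in every characteristic other than $2$, and Proposition~\ref{p:cubic} contains the theorem of Crabbe and Leuschke over any infinite field. We make no claim about tameness in positive characteristic, and our proof of the Second Theorem needs characteristic zero.

Several cases were known. Drozd and Greuel \cite{DG} settled reduced curves, and minimally elliptic surface singularities are settled in \cite{DGK}. Drozd and Tovpyha \cite{DT} gave criteria for graded rings, and Faenzi and Pons-Llopis \cite{FP} classified the reduced standard graded rings of wild type. According to \cite{DT}, Bondarenko's dissertation proves wildness for hypersurfaces of dimension at least $3$ and multiplicity at least $3$. The Main Theorem puts no condition on the dimension, the multiplicity or the singular locus, and needs no grading.

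In \S\ref{s:wild} we fix conventions and show how to add squares to a wild power series. In \S\ref{s:cubic} we treat three or more variables, using the factorizations attached to points in \cite{BGS} and the method of inflating them and comparing coefficients from \cite{CL}. In \S\ref{s:curves} we treat plane curves, reduced or not, by the method of overrings used in \cite{DG}. The Main Theorem is proved in \S\ref{s:main}. The Second Theorem is proved in \S\ref{s:second}, from a trace criterion established in \S\ref{s:trace}.

\section{Wildness and Matrix Factorizations}\label{s:wild}

The field $k$ is always infinite, and unadorned tensor products are over $k$.

\begin{definition}
A \emph{representation embedding} is an exact $k$-linear functor that preserves indecomposability and non-isomorphism. The ring $R$ has \emph{wild CM type} if the finite-dimensional modules over each finite-dimensional $k$-algebra admit a representation embedding into the MCM $R$-modules.
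\end{definition}

It is enough to embed the finite-dimensional $k\langle x,y\rangle$-modules; see \cite[\S1]{CL}. We do this through the following example.

\begin{example}[Drozd \cite{Dr}; see {\cite[\S1]{CL}}]
Let $D=k[a,b]/(a^2,ab^2,b^3)$, with maximal ideal $\n$. All $D$-modules will be finite-dimensional. There is a representation embedding $V\mapsto M_V$ from $k\langle x,y\rangle$-modules to $D$-modules in which $M_V=V^{15}\oplus V^2\oplus V^{15}$ and
\[
a=\begin{bmatrix}0&0&1\\0&0&0\\0&0&0\end{bmatrix},\qquad
b=\begin{bmatrix}B_1&0&B_2\\0&0&B_3\\0&0&B_1\end{bmatrix},\qquad B_1^2=0,\quad B_3B_1=0 .
\]
We call the indecomposable modules $M=M_V$ \emph{Drozd modules}. The submodule $aM+\n^2M$ is the first of the three summands, while the second lies in the socle. Hence
\begin{equation}\label{e:soc}
\soc M\not\subseteq aM+\n^2M .
\end{equation}
\end{example}

Call an exact $k$-linear functor on $D$-modules \emph{strict} if it sends Drozd modules to indecomposable objects, and non-isomorphic ones to non-isomorphic objects. By Krull--Schmidt, a strict functor to the MCM $R$-modules makes $R$ wild.

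Let $S$ be a power series ring with maximal ideal $\m$, and let $g\in\m^2$, possibly zero. We regard a matrix factorization $X$ of $g$ as a $\mathbb Z/2$-graded finite free $S$-module with an odd operator $d$ such that $d^2=g$. Morphisms are even maps commuting with $d$. The factorization is \emph{reduced} if $d\equiv0$ modulo $\m$, and $\Sigma X$ denotes $X$ with its parity reversed. For $g\neq0$, taking cokernels is a representation embedding from reduced factorizations to MCM $S/(g)$-modules, and $\Sigma$ corresponds to the first syzygy \cite{Ei}.

\begin{definition}
The series $g$ is \emph{wild} if there is a strict functor $X$ from $D$-modules to reduced matrix factorizations of $g$. It is \emph{asymmetrically wild} if $X$ can be chosen with $X(M)\not\cong\Sigma X(N)$ for all Drozd modules $M,N$.
\end{definition}

We shall often use that the constant term of a morphism of reduced factorizations commutes with the linear part of $d$. The next lemma is a form of Kn\"orrer's results \cite{Kn}.

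\begin{lemma}\label{l:squares}
Let $u,v,w$ be new variables. If $g$ is wild, then so is $g+uv$. If $g$ is asymmetrically wild, then $g+w^2$ is wild.
\end{lemma}

\begin{proof}
Let $X^\sharp$ be $X\oplus\Sigma X$, with scalars extended, equipped with the operator $\left[\begin{smallmatrix}d&u\\v&-d\end{smallmatrix}\right]$. In the second case put $u=v=w$. This defines an exact functor to reduced factorizations.

Let $X,Y$ be images of Drozd modules, and let $\phi\colon X^\sharp\to Y^\sharp$ be a morphism. Setting the new variables to zero gives a morphism $(\phi_{ij})\colon X\oplus\Sigma X\to Y\oplus\Sigma Y$. Comparing the coefficients of the new variables shows that $\phi_{11}\equiv\phi_{22}$ modulo $\m$, and in the first case also that $\phi_{12}\equiv\phi_{21}\equiv0$. In the second case $\phi_{12}$ and $\phi_{21}$ are non-isomorphisms between indecomposables, so they lie in the radical. In both cases $\phi$ is invertible if and only if $\phi_{11}$ is. So $X^\sharp\cong Y^\sharp$ implies $X\cong Y$. When $X=Y$, one of $\phi$ and $1-\phi$ is invertible, because $\End X$ is local. Thus $X^\sharp$ is indecomposable.
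\end{proof}

\section{Three or More Variables}\label{s:cubic}

Let $S=k[\![z,y_1,\dots,y_n]\!]$ with $n\geq2$. Suppose that $g=\sum p_iq_i$ with $p_i,q_i\in\m\otimes D$, where $i$ runs either from $1$ to $n$ or from $0$ to $n$. Let $K$ be the exterior algebra over $S\otimes D$ on generators $e_i$, with the operator
\[
d=\sum (p_ie_i^*+q_ie_i),
\]
where $e_i^*$ is contraction. Then $M\mapsto K_M=K\otimes_DM$ is an exact functor to reduced factorizations of $g$. We always arrange that
\[
p_i\equiv y_i-c_iz,\qquad q_i\equiv0\pmod{\m^2\otimes D}\qquad(1\leq i\leq n),
\]
with $c_i\in\n$, $c_1=a$ and $c_2=b$. The linear parts of $p_0$ and $q_0$ will not involve $z$ or the $y_i$. At one point $S$ will have a further variable $w$.

Let $C_M\subseteq K_M/\m K_M$ be the common kernel of $e_1^*,\dots,e_n^*$. It is $M$ if the index $0$ is absent, and $M\oplus e_0M$ otherwise.

\begin{lemma}\label{l:theta}
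Let $\phi\colon K_M\to K_N$ be an even or odd $S$-linear map commuting with $d$. Its constant term $\bar\phi$ restricts to a $D$-linear map $\theta\colon C_M\to C_N$. If $\phi$ is an idempotent endomorphism and $\theta=0$, then $\phi=0$.
\end{lemma}

\begin{proof}
The coefficients of $y_i$ and $z$ show that $\bar\phi$ commutes with $e_1^*,\dots,e_n^*$ and with $\sum_{j\geq1}c_je_j^*$. So $\theta$ is defined. For $v\in C_M$ and $i,j\geq1$ we have $e_j^*\bar\phi(e_iv)=\delta_{ij}\theta(v)$. Therefore
\[
\theta(c_iv)=\bar\phi\Big(\sum_jc_je_j^*e_iv\Big)=\sum_jc_je_j^*\bar\phi(e_iv)=c_i\theta(v).
\]
If $\phi$ is a non-zero idempotent, then the image of $\bar\phi$ is non-zero and stable under the anticommuting square-zero operators $e_i^*$. It therefore meets $C_M$, and $\theta\neq0$.
\end{proof}

\begin{prop}\label{p:cubic}
Let $g\in\m^3$ have cubic part $g_3$, possibly zero.
\begin{enumerate}
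\item[(i)] If $n\geq3$ and $(1:0:\dots:0)$ is a smooth point of the hypersurface $g_3=0$, then $g$ is asymmetrically wild.
\item[(ii)] If $g_3=\lambda zy_1^2+H(y_1,\dots,y_n)$ with $\lambda\in k$, then $g$ is wild. If moreover $k$ is algebraically closed of characteristic not $2$, then $g+w^2$ is wild.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We may assume that $z^2y_n$ occurs in $g_3$. By Hensel's lemma there is an $\eta$ in the maximal ideal of $D[\![z]\!]$ with
\[
z^{-3}g(z,az,bz,0,\dots,0,\eta z)=0 .
\]
Put $(p_1,\dots,p_n)=(y_1-az,\,y_2-bz,\,y_3,\dots,y_{n-1},\,y_n-\eta z)$. Together with $z$ these are coordinates over $D$, so $g=\sum p_iq_i$ with $q_i\in\m^2\otimes D$. Here $C_M=M$, so the functor is strict by Lemma~\ref{l:theta}. An odd map has $\theta=0$ for reasons of parity, so it is not invertible.

(ii) Put $c=(a,b,0,\dots,0)$ and $p_i=y_i-c_iz$. Since $a^2=0$ and $\n^3=0$, we have $g_3(1,c)=0$. So $g(z,cz)=z^4u$ with $u\in D[\![z]\!]$; let $u_0\in k$ be the residue of $u$. Write
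\[
g=z^4u+\sum_{i=1}^np_iq_i
\]
by factoring $y_1^2-a^2z^2$ and taking divided differences of $H$ and of the higher terms. Then $q_i\in\m^2\otimes D$, and the image $\bar q_i\in S$ of $q_i$ modulo $\n$ has quadratic part in $k\,zy_1+k[y_1,\dots,y_n]$. Consequently
\begin{equation}\label{e:q}
\text{the coefficient of $z^2$ in $\bar q_i(z,cz)$ lies in $aD+\n^2$.}
\end{equation}
Take $p_0=z^2$ and $q_0=z^2u$, and put $J=e_0^*+u_0e_0$. We claim that, for $\phi$ and $\theta$ as in Lemma~\ref{l:theta},
\begin{equation}\label{e:link}
\theta Jv\equiv J\theta v\pmod{(aD+\n^2)C_N}\qquad\text{for all }v\in\soc C_M .
\end{equation}

Let $\pi\colon K_N\to S\otimes C_N$ be the projection killing the monomials that involve some $e_i$ with $i\geq1$. Since $\n v=0$, the equation $\pi\phi dv=\pi d\phi v$ reads
\[
z^2\pi\phi(e_0^*+ue_0)v+\sum_{i\geq1}\bar q_i\,\pi\phi(e_iv)
=z^2(e_0^*+ue_0)\pi\phi v+\sum_{i\geq1}p_i\,\pi e_i^*\phi v .
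\]
Substitute $y_i=c_iz$, with $c_i$ acting on $N$. The last sum disappears. Now take the coefficient of $z^2$, using \eqref{e:q} and $\theta v\in\soc C_N$. This gives \eqref{e:link}.

Let $M,N$ be Drozd modules. An even $\theta$ consists of $D$-linear maps $\theta_0,\theta_1\colon M\to N$, acting on $M$ and on $e_0M$. An isomorphism $K_M\cong K_N$ therefore gives $M\cong N$. If $\phi$ is an idempotent endomorphism, then $\theta_0,\theta_1\in\{0,1\}$. Taking $v=e_0m$ in \eqref{e:link} gives $\theta_0m\equiv\theta_1m$ for all $m\in\soc M$, so $\theta_0=\theta_1$ by \eqref{e:soc}. By Lemma~\ref{l:theta}, $\phi$ is $0$ or $1$. Thus $g$ is wild.

Suppose that $u_0=0$ and $\phi$ is odd, and write $\theta m=e_0\theta'm$ for $m\in M$. Taking $v=m$ in \eqref{e:link} gives $\theta'(\soc M)\subseteq aN+\n^2N$. By \eqref{e:soc}, $\theta'$ is not an isomorphism. So $g$ is asymmetrically wild, and $g+w^2$ is wild by Lemma~\ref{l:squares}.

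Suppose instead that $u_0\neq0$. Choose $s\in D[\![z]\!]$ with $s^2=-u$, and use $p_0=w+z^2s$ and $q_0=w-z^2s$ to factor $g+w^2$. The coefficient of $w$ shows that an even $\theta$ commutes with $e_0+e_0^*$, so $\theta_0=\theta_1$. The functor is strict by Lemma~\ref{l:theta}.
\end{proof}

\section{Plane Curves}\label{s:curves}

In this section $S=k[\![y,z]\!]$ and $R=S/(g)$ with $g\neq0$. Let $x\in\m$ be a non-zerodivisor on $R$, let $R\subseteq R'\subseteq R[1/x]$ be a finite extension, and let $B$ be $R'/xR'$ or $R'/x^2R'$. For a $D$-module $M$, let $W(M)$ be a sum of $r$ copies of $M$. Suppose given an exact subfunctor $V(M)\subseteq B\otimes W(M)$ of $R$-modules that generates $B\otimes W(M)$ over $B$. Let $L(M)$ be the preimage of $V(M)$ in $R'\otimes W(M)$. It is an MCM $R$-module of rank $r\dim M$.

Call a $B$-linear map $B\otimes W(M)\to B\otimes W(M')$ \emph{admissible} if it carries $V(M)$ into $V(M')$.

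\begin{lemma}\label{l:lattice}
The series $g$ is asymmetrically wild if the following hold.
\begin{enumerate}
\item[(a)] Each admissible map determines, additively and functorially, a $D$-linear map $\sigma\colon M\to M'$, and an admissible endomorphism with $\sigma=0$ is nilpotent.
\item[(b)] There is a constant $\mu>2r$ such that $\dim L(M)/\m L(M)=\mu\dim M$ for all $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
After inverting $x$, an $R$-linear map $L(M)\to L(M')$ becomes $R'$-linear. Since $R'L(M)=R'\otimes W(M)$, it induces an admissible map. So $L$ is strict by (a) and Nakayama's lemma.

By (b) the functor $L/\m L$ is exact, so $L(D)/\m L(D)$ is free over $D$. Lifting a basis gives natural minimal $S$-free covers of the modules $L(M)=L(D)\otimes_DM$. These give an exact functor to matrix factorizations. The factorizations are reduced, since for indecomposable $M$ the module $L(M)$ is indecomposable and not free. Finally, the ratio of rank to number of generators is $r/\mu<1/2$ for $L(M)$, and $1-r/\mu>1/2$ for its first syzygy.
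\end{proof}

Three of the four constructions below use the same linear algebra. Put
\[
P=M^3,\qquad Q=M^2,\qquad U=\{(m,am,bm):m\in M\}\subseteq P,
\]
and let $\alpha,\beta\colon P\to Q$ delete the last and the first coordinate respectively. The maps $\alpha$, $\beta$ and $\alpha-\beta$ are surjective. We use the same letters for the data attached to $M'$. Suppose that linear maps $\sigma_P,\sigma_Q$ satisfy
\begin{equation}\label{e:kron}
\sigma_Q\alpha=\alpha\sigma_P,\qquad\sigma_Q\beta=\beta\sigma_P,\qquad\sigma_P(U)\subseteq U .\tag{$*$}
\end{equation}
The first two equations force $\sigma_P$ and $\sigma_Q$ to be block diagonal with a single repeated block $\sigma$. The inclusion then says that $\sigma$ is $D$-linear.

We write $Q_0,Q_1$ for two copies of $Q$, and $q_0,q_1$ for the copies of $q\in Q$. Inside braces, $p,q,u$ range over $P,Q,U$.

\begin{prop}\label{p:curves}
Let $g$, possibly zero, lie in one of the ideals
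\[
(y^4,y^3z)+\m^5,\qquad (y^3,\,y^2z^3,\,yz^5,\,z^7).
\]
Then $g$ is asymmetrically wild.
\end{prop}

\begin{proof}
An element of the second ideal of order at least $4$ lies in the first. So for $g\neq0$, up to a scalar and a linear change of coordinates, there are four cases.

In the first three, let $e=\ord g$, let $x$ be a linear form not dividing the leading form $g_e$, and put $R'=R[\m/x]$ and $B=R'/xR'$. Then $B$ is the coordinate ring of the subscheme $g_e=0$ of $\mathbb P^1$, and $\m$ annihilates it. Since $\m L$ contains $x^2R'\otimes W$, we have
\begin{equation}\label{e:gens}
\dim L/\m L=\dim V+\operatorname{codim}_{B\otimes W}\big((y/x)V+(z/x)V\big).
\end{equation}

\emph{Case 1: $e\geq5$.} We may take $x=z$, so that $B$ has basis $1,t,\dots,t^{e-1}$ with $t=y/z$. Put $W=M$, $h=t^2+at+bt^3$ and $V=M+hM$. An admissible map has the form $\sigma+h\rho$ with $\sigma,\rho\in\Hom_k(M,M')$, and
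\[
(\sigma+h\rho)h=\sigma'+h\rho'
\]
for some $\sigma',\rho'\in\Hom_k(M,M')$. The coefficient of $t^4$ shows that $\rho$ is annihilated by a unit of the local ring $D\otimes D$, which acts on $\Hom_k(M,M')$ from both sides. So $\rho=0$. The remaining coefficients give $\rho'=\sigma$, $\sigma a=a\sigma$ and $\sigma b=b\sigma$. This proves (a). The elements $1,t,h,th$ are part of a $D$-basis of $B\otimes D$. So \eqref{e:gens} gives $\mu=e-2>2=2r$.

\emph{Case 2: $g_e=y^4$.} Take $x=z$, so that $B=k[t]/(t^4)$. Let $W=Q\oplus P$, with $Q$ in degree $0$ and with $P$ and $t$ in degree $1$. Let $V$ have the graded components
\[
V_0=Q,\quad V_1=P,\quad V_2=\{t^2\alpha p+tp\},\quad V_3=\{t^3\beta p+t^2p\},\quad V_4=t^3U .
\]
The homogeneous components of an admissible map are admissible, and have degree at least $-1$. A component $\phi$ of degree $-1$ kills $Q$ and maps $P$ into $Q$. Applying it to $V_2$ gives $t\phi(P)\subseteq V_1\cap tQ=0$, so $\phi=0$. The component of degree $0$ preserves $Q$ and $P$, and $V_2,V_3,V_4$ give \eqref{e:kron}. This proves (a).

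The space $V+tV$ contains $Q,P,tQ,tP$. It contains $t^2Q$ by $V_2$, and $t^3P=tV_3$. It contains $t^3Q$ and $t^2P$ by $tV_2+V_3$, since $\alpha-\beta$ is surjective. So $\mu=12>10=2r$.

\emph{Case 3: $g_e=y^3z$.} Take $x=y+z$. Then $B=B_0\times k$, where $B_0=k[t]/(t^3)$ and $t=y/z$. Up to a common unit, $y/x$ and $z/x$ are $(t,1)$ and $(1,0)$. Let $W=Q_0\oplus Q_1\oplus P$, with $Q_0$ in degree $0$ and with $Q_1$, $P$ and $t$ in degree $1$. Define graded subspaces $V^-\subseteq V^+$ of $B_0\otimes W$ by
\[
\begin{array}{c|l|l}
\text{degree}&V^-&V^+\\\hline
0&Q_0&Q_0\\
1&Q_1&Q_1+\{t(\alpha p)_0+p\}\\
2&tP&tP+\{t^2q_0+tq_1\}\\
3&\{t^2(\beta u)_1+t^2u\}&\{t^2(\beta p)_1+t^2p\}
\end{array}
\]
The quotient $V^+/V^-$ is naturally a sum of seven copies of $M$, and we identify it with $W$. Put
\[
V=\{(v,\,v+V^-):v\in V^+\}\subseteq(B_0\otimes W)\oplus W=B\otimes W .
\]
An admissible map amounts to a $B_0$-linear map preserving $V^-$ and $V^+$.

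A component $\phi$ of degree $-1$ maps $Q_1\oplus P$ into $Q_0$. Both $V_1^-$ and $V_1^+$ meet $tQ_0$ in zero. So $V_2^-$ gives $\phi(P)=0$, and $V_2^+$ gives $\phi(Q_1)=0$. The component of degree $0$ preserves $Q_0$, $Q_1$ and $P$, because of $V^-_0,V^-_1,V^-_2$. Its actions on $Q_0$ and $Q_1$ agree because of $V^+_2$. Then $V_1^+,V_3^+,V_3^-$ give \eqref{e:kron}. This proves (a).

The codimension in \eqref{e:gens} equals that of $V^++tV^-$ in $B_0\otimes W$. This space contains $Q_0,Q_1,tP,tQ_0,tQ_1,t^2P$. By the last three rows of the table it also contains $P$, $t^2Q_0$ and $t^2Q_1$. So $\mu=15>14=2r$.

\emph{Case 4: $e=3$.} By Weierstrass preparation, $g$ is a unit times $y^3+c_1z^3y^2+c_2z^5y+c_3z^7$ with $c_i\in k[\![z]\!]$. Put $t=y/z^2$, $R'=R[t]$ and $B=R'/z^2R'$. Then $t^3=-z(c_1t^2+c_2t+c_3)$. So $B$ has basis $z^it^j$ with $i\leq1$ and $j\leq2$, and the degrees $\deg t=1$, $\deg z=3$ define a multiplicative decreasing filtration on $B$. Let $W=Q_0\oplus Q_1\oplus P$, with the summands in degrees $0,1,2$. Let $V$ be the sum of
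\begin{gather*}
V_0=Q_0,\qquad V_1=Q_1,\qquad V_2=P,\qquad V_3=zQ_0+\{t^2(\beta u)_1+tu\},\\
V_4=zQ_1+\{zt(\alpha p)_0+t^2p\},\qquad V_5=zP+\{zt^2q_0+ztq_1\},\\
V_6=\{zt^2(\beta p)_1+ztp\},\qquad V_7=zt^2P .
\end{gather*}
This is an $R$-submodule, since $zV_i\subseteq V_{i+3}$ and $yB=0$.

The lowest-degree component $\phi$ of an admissible map is linear over $\operatorname{gr}B$ and still preserves $V$. Its degree is at least $-2$.
\begin{itemize}
\item In degree $-2$, $\phi$ kills $Q_0$ and $Q_1$ and maps $P$ into $Q_0$. Applying it to $V_4$ gives $t^2\phi(P)\subseteq V_2\cap t^2Q_0=0$, so $\phi=0$.
\item In degree $-1$, $\phi$ kills $Q_0$, maps $Q_1$ into $Q_0$, and maps $P$ into $Q_1$. Applying it to $V_4$ and $V_5$ gives $t^2\phi(P)\subseteq V_3\cap t^2Q_1=0$ and $zt\phi(Q_1)\subseteq V_4\cap ztQ_0=0$, so $\phi=0$.
\item In degree $0$, $\phi$ preserves $Q_0$, $Q_1$ and $P$. Its actions on $Q_0$ and $Q_1$ agree by $V_5$, and $V_4,V_6,V_3$ give \eqref{e:kron}.
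\end{itemize}
This proves (a).

The module $\m L$ contains $z^3R'\otimes W$, $z^2W$ and $z^2tW=yW$. Multiplying lifts of $V_5,V_6,V_7$ by $z$ shows that it also contains $z^2t^2W$. Hence $L/\m L=V/zV$, and $\mu=26-11=15>14=2r$.

It remains to treat $g=0$. Take the factorizations $(\Phi,\Psi)$ of $y^5$ from Case 1 and replace them by $(\Phi,0)$. This does not change the morphisms, since $\Phi$ is injective and determines $\Psi$. Moreover $(\Phi,0)$ is never isomorphic to a shift $(0,\Phi')$.
\end{proof}

\section{Proof of the Main Theorem}\label{s:main}

Let $k$ be algebraically closed of characteristic not $2$, and let $f\neq0$ have order at least $2$. By the splitting lemma we may write
\[
f=g(x_1,\dots,x_c)+(\text{the sum of the squares of the other variables}),
\]
where $g$, possibly zero, has no terms of degree less than $3$. Call a ternary cubic form \emph{nodal} if it is non-zero and the curve it defines is smooth or has only ordinary double points.

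\begin{theorem}\label{t:main}
The hypersurface $R$ defined by $f$ has wild CM type in each of the following cases:
\begin{enumerate}
\item[(i)] $c\geq4$;
\item[(ii)] $c=3$, and the cubic part $g_3$ of $g$ is not nodal;
\item[(iii)] $c=2$, and in some coordinates $g$ lies in one of the ideals of Proposition~\ref{p:curves}.
\end{enumerate}
If $k$ has characteristic zero, then in all other cases $R$ is on the list.
\end{theorem}

\begin{proof}
A sum of two squares is a product $uv$. So by Lemma~\ref{l:squares} it suffices to show that $g$ and $g+w^2$ are wild.

In case (i), if $g_3$ has a simple irreducible factor, then $g_3=0$ has a smooth point and Proposition~\ref{p:cubic}(i) applies. Otherwise $g_3$ is a scalar multiple of the cube of a linear form, and Proposition~\ref{p:cubic}(ii) applies. In case (ii) there is a point at which $g_3$ vanishes to order at least $2$, with quadratic term a square or zero. Moving this point to $(1:0:0)$, we may apply Proposition~\ref{p:cubic}(ii). Case (iii) is Proposition~\ref{p:curves}.

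The last assertion is the classical computation of normal forms \cite{AGV}. We recall it because the singularity need not be isolated. Let $g_0$ be a weighted leading form of $g$. Successive coordinate changes, which converge formally, reduce the higher terms of $g$ to combinations of any set of monomials that spans the Jacobian algebra of $g_0$ in those degrees. Multiplying $g$ by a unit does not change $R$ up to isomorphism, since units are squares.

If $c\leq1$ we have type $A_n$ with $n\leq\infty$. If $c=2$ and $g_3\neq0$ has two distinct linear factors, we have type $D_n$ with $n\leq\infty$.

Suppose that $c=2$ and $g_3=y^3$. We may take $g=y^3+A(z)y+B(z)$ with $\ord A\geq3$ and $\ord B\geq4$. If $\ord A=3$ or $\ord B\leq5$, the type is $E_6$, $E_7$ or $E_8$. Otherwise, give $y,z$ the weights $2,1$. Since (iii) fails, the leading form is not a cube, so it is equivalent either to $T_{36}$ or to $y^3+y^2z^2$.

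If $c=2$ and $g_3=0$, then, since (iii) fails, the quartic part of $g$ is non-zero and has no triple factor. It is equivalent to $T_{44}$, $x^4+x^2y^2$ or $x^2y^2$. If $c=3$, the nodal cubic $g_3$ is equivalent to $T_{333}$, $x^3+y^3+xyz$, $x^3+xyz$ or $xyz$.

For $T_{36}$, $T_{44}$ and $T_{333}$ the Jacobian algebra vanishes above the degree of $g_0$, so $g$ is equivalent to $g_0$. For the other six forms, it is spanned in those degrees by powers of the variables that have no pure power in $g_0$. Hence $g$ is equivalent to
\[
x^2y^2+u_1x^p+u_2y^q\qquad\text{or}\qquad xyz+u_1x^p+u_2y^q+u_3z^r,
\]
with units $u_i$ and possibly infinite exponents, where $2/p+2/q<1$ or $1/p+1/q+1/r<1$ respectively. These strict inequalities let us make every $u_i$ equal to $1$ by multiplying $g$ and the variables by units.
\end{proof}

\begin{remark}\label{r:sharp}
No hypersurface on the list is wild over $\C$. Let $k_0\subset\C$ be a sufficiently large countable field of definition. For the surfaces on the list, the classifications in \cite{BGS,Kahn,DGK,BD} describe each indecomposable MCM module by discrete data and at most one continuous parameter. Its isomorphism class therefore has a finite orbit under $\operatorname{Aut}(\C/k_1)$, for some $k_1$ of transcendence degree at most $1$ over $k_0$. This property survives adding or removing a square: by \cite{Kn}, every indecomposable factorization on either side is a summand of one obtained from an indecomposable on the other.

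A wild ring does not have this property. Indeed, an embedding of the representations of the Kronecker quiver with three arrows is given by a bimodule, which we may assume defined over $k_0$. The image of the representation $(1,s_1,s_2)$, with $s_1,s_2$ algebraically independent over $k_0$, has an infinite orbit for every such $k_1$.
\end{remark}

\section{Families and Traces}\label{s:trace}

From now on $k$ is algebraically closed of characteristic zero, and $(R,\m)$ is any complete CM local $k$-algebra with residue field $k$. Let $T=\Spec\Lambda$ be a smooth connected affine surface, and let $R_\Lambda$ be the $\m$-adic completion of $R\otimes\Lambda$. A \emph{family} is a finitely generated $R_\Lambda$-module $\cX$.

For a closed point $t\in T$, a choice of local parameters gives a surjection $\Lambda\to D$ supported at $t$. For a $D$-module $M$ we write $\cX_M=\cX\otimes_\Lambda M$. In particular $\cX_k$ is the fiber at $t$.

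Apply generic freeness to $\operatorname{gr}_\m\cX$. For general $t$, all the modules $\cX/\m^i\cX$ are then flat over $\Lambda$ at $t$, so $\cX$ is flat over $\Lambda$ at $(\m,t)$. It follows that, given finitely many maps of families, their kernels, images and cokernels commute with $-\otimes_\Lambda M$ for general $t$ and all $M$. We use this freely.

The next proof uses traces to control direct summands, in the spirit of Benson and Carlson \cite{BC}.

\begin{prop}\label{p:trace}
Let $\cX$ be a family, and let $\cV_2\subseteq\cV_1\subseteq\cX^s$ be subfamilies such that $\cG=\cV_1/\cV_2$ is annihilated by $\m$ and has positive rank over $\Lambda$. Assume that, for general $t$, the fiber $\cX_k$ is MCM, and that every $R$-linear map $\cX_M\to\cX_N$ carries $(\cV_i)_M$ into $(\cV_i)_N$ and induces a $D$-linear map $\cG_M\to\cG_N$. Then $R$ has wild CM type.
\end{prop}

\begin{proof}
We first replace $\cX$ by a suitable summand. Put $\cE=\End_{R_\Lambda}(\cX)$. The families $\cE\cV_i/\cV_i$ have zero general fiber, so after shrinking $T$ the algebra $\cE$ preserves each $\cV_i$. Over the algebraic closure of the function field of $T$, the finite algebra $\cE/\m\cE$ has a primitive idempotent acting non-trivially on $\cG$. After replacing $T$ by a connected affine scheme \'etale over it, this idempotent is defined over $\Lambda$, and it lifts to $\cE$ by completeness. The hypotheses pass to the corresponding summand of $\cX$. So, shrinking $T$ again, we may assume that
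\[
\cE/\m\cE=\Lambda\oplus J
\]
with $J$ a nilpotent ideal. We may also assume that the successive quotients of the $J$-adic filtrations of $\cG$ and of $\cX/\m\cX$ are free over $\Lambda$. Let $r$ and $\mu$ be the ranks of $\cG$ and $\cX/\m\cX$.

Fix a general $t$. The functor $M\mapsto\cX_M$ is exact and takes MCM values. If $\cX_M\cong\cX_N$, then $M^r\cong\cG_M\cong\cG_N\cong N^r$ as $D$-modules, so $M\cong N$.

Now let $M$ be indecomposable of dimension $n$, and let $e\in\End_R(\cX_M)$ be idempotent. Put $D^\vee=\Hom_k(D,k)$, and let $\chi\in D^\vee$ be the residue map. Choose a basis $m_i$ of $M$, with dual basis $m_i^*$, and define $D$-linear maps $\omega_i\colon M\to D^\vee$ by $\omega_i(m)(c)=m_i^*(cm)$. The \emph{partial trace} of $e$ is
\[
\varepsilon\colon\cX\to\cX\otimes_\Lambda D^\vee,\qquad \varepsilon(x)=\sum_i(1\otimes\omega_i)\,e(x\otimes m_i).
\]
It is $R_\Lambda$-linear, because $cm_i=\sum_jc_{ji}m_j$ implies $c\,\omega_j=\sum_ic_{ji}\omega_i$. The formula is compatible with passing to $\cG$ and to $\cX/\m\cX$. On a free $\Lambda$-module, where $e$ is a matrix $(e_{uv})$ over $\End_k(M)$, the entries of $\varepsilon$ are the functionals $c\mapsto\tr(ce_{uv})$.

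Computing $\cE$ as a kernel from a presentation of $\cX$ shows that, for general $t$,
\[
\Hom_{R_\Lambda}(\cX,\cX\otimes_\Lambda D^\vee)=\cE\otimes_\Lambda D^\vee .
\]
Let $\lambda\in D^\vee$ be the image of $\varepsilon$ under the projection $\cE\to\Lambda$. On each successive quotient of the two $J$-adic filtrations, $\varepsilon$ acts as $x\mapsto x\otimes\lambda$.

On $\cG_M$ the entries of $e$ lie in the local ring $\End_D(M)$. Their residues form an idempotent endomorphism $\pi$ of $\cG_k$, and $\tr(ce_{uv})=n\chi(c)\pi_{uv}$. So $\varepsilon$ acts on $\cG$ as $n\pi\otimes\chi$. Projecting to the non-zero free module $\cG/J\cG$, we find that $\lambda=n\kappa\chi$ for a scalar $\kappa$, and that $\pi$ induces multiplication by $\kappa$ on $(\cG/J\cG)_k$. Thus $\kappa\in\{0,1\}$.

On $\cX/\m\cX$ the trace of $\varepsilon$ is $\mu\lambda$. Evaluating at $1\in D$, we see that $e$ has trace $\mu n\kappa$ on the $\mu n$-dimensional space $\cX_M/\m\cX_M$. In characteristic zero the trace of an idempotent is its rank. So $e$ is $0$ or $1$ modulo $\m$, and hence is $0$ or $1$. The functor is therefore strict.
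\end{proof}

\section{Proof of the Second Theorem}\label{s:second}

For part (i) we use syzygies of curves in the singular locus, as Huneke and Leuschke \cite{HL} did for rings of countable type. Our curves have two highly tangent branches, each of which carries one parameter.

\begin{theorem}
If the singular locus of $R$ has dimension at least $2$, then $R$ has wild CM type.
\end{theorem}

\begin{proof}
Let $d=\dim R$. Choose a prime $\p$ such that $R_\p$ is singular and $B=R/\p$ has dimension $2$. Choose $y,z\in\m$ giving a Noether normalization $P=k[\![y,z]\!]\subseteq B$. Let $F$ be a minimal $R$-free resolution of $B$, and put $\bar F=F\otimes_RB$.

The module $H_{d+1}(\bar F)=\Tor^R_{d+1}(B,B)$ is non-zero at $\p$, so it has positive rank over $P$. Hence there are a cycle $\xi\in\bar F_{d+1}$ and a $P$-linear map $\psi\colon\bar F_{d+1}\to P$, vanishing on boundaries, such that $\delta=\psi(\xi)\neq0$. After a linear change of $y,z$ we may assume that $y\nmid\delta$. Fix $l\geq1$ with $\delta\notin(y,z^l)$.

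Put $\Lambda=k[t_1,t_2,(t_1-t_2)^{-1}]$ and $h_i=y-t_iz^l$. Let $\cX$ be a $d$-th syzygy over $R_\Lambda$ of $R_\Lambda/(\p,h_1h_2)$. Its general fiber is a $d$-th syzygy over $R$, so it is MCM. The family
\[
\cT=H_1(\cX\otimes_RF)\cong\Tor_{d+1}^{R_\Lambda}\big(R_\Lambda/(\p,h_1h_2),\,R_\Lambda/\p R_\Lambda\big)
\]
is a subquotient of some $\cX^s$, and $h_1h_2$ annihilates it. Let $\cK_i\subseteq\cT$ consist of the elements killed by a power of $zh_i$, and put
\[
\cG=\cT/(\cK_1+\cK_2+\m\cT).
\]

Let $t$ be general. Then $\cT_M=H_1(\cX_M\otimes_RF)$ is functorial for $R$-linear maps of the modules $\cX_M$. The element $zh_i$ is nilpotent on $(\cK_i)_M$ and injective on $(\cT/\cK_i)_M$. Its action on $\cT_M$ differs by a commuting nilpotent operator from that of its value at $t$, which is an element of $R$. So $(\cK_i)_M$ is the submodule killed by powers of that element, and $R$-linear maps preserve it.

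On $(\cT/\cK_2)_M$ we have $y=t_1z^l$, and $z$ is injective. So $R$-linear maps between these modules commute with $t_1$. In the same way, $R$-linear maps between the modules $(\cT/\cK_1)_M$ commute with $t_2$. Since $\cG_M$ is a quotient of both, the induced maps $\cG_M\to\cG_N$ are $D$-linear.

By Proposition~\ref{p:trace}, it remains to show that $\cG_k\neq0$ for general $t$. Write $h_i$ also for its value at $t$. Then $\cT_k=H_{d+1}(\bar F/h_1h_2\bar F)$, and $\psi$ induces a $P$-linear map $\cT_k\to P/(h_1h_2)$ sending the class of $\xi$ to $\delta$. This map sends $(\cK_1)_k$ into $(h_2)$ and $(\cK_2)_k$ into $(h_1)$. Since $\delta\notin(y,z^l)=(h_1,h_2)$, we have $\cT_k\neq(\cK_1)_k+(\cK_2)_k$. Nakayama's lemma gives $\cG_k\neq0$.
\end{proof}

For part (ii) we pass to a finite cover with many line bundles. As in Kahn's work \cite{Kahn}, the modules are then studied by restricting bundles to the exceptional curve.

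\begin{lemma}\label{l:cover}
Let $R$ be a normal surface singularity that is not log canonical. There are a finite Galois extension $R\subseteq R'$ of normal local domains, \'etale over the punctured spectrum, and an equivariant resolution $Y\to\Spec R'$ whose reduced exceptional curve $E$ has simple normal crossings and satisfies $\dim H^1(E,\mathcal O_E)\geq2$.
\end{lemma}

\begin{proof}
The singularity is algebraic \cite{Ar}. Suppose first that $k=\C$. We use three known facts.
\begin{itemize}
\item The link of a normal surface singularity is a closed orientable irreducible $3$-manifold \cite{Ne}.
\item If the fundamental group of the link is finite or solvable, then the singularity is a finite quotient of a smooth, simple elliptic or cusp singularity, and is log canonical. This goes back to Mumford, Wagreich and Karras; see \cite[\S7]{BD08}.
\item A closed orientable irreducible $3$-manifold whose fundamental group is neither finite nor solvable has finite covers with arbitrarily large first Betti number. See \cite{AFW}, and \cite{Lu} for manifolds containing an essential torus.
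\end{itemize}
So the link has a finite Galois cover with $b_1\geq3$. This cover is the link of a normal singularity $R'$ that is finite over $R$ and \'etale over the punctured spectrum. Take an equivariant resolution with simple normal crossings. Let $\gamma$ be the sum of the genera of the components of $E$, and let $\nu$ be the first Betti number of the dual graph. Then $b_1=2\gamma+\nu$, so $\dim H^1(E,\mathcal O_E)=\gamma+\nu\geq2$.

In general the singularity is defined over a countable algebraically closed subfield $k_0\subseteq k$, which we embed in $\C$. The cover found over $\C$ is algebraic over an \'etale neighborhood of the singular point \cite{Ar}. Spread it out, with its group action and resolution, over a finitely generated $k_0$-algebra, and specialize at a general closed point. This gives a cover over $k_0$, and hence over $k$, with the same $\gamma$ and $\nu$.
\end{proof}

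\begin{theorem}
A normal surface singularity $R$ that is not log canonical has wild CM type.
\end{theorem}

\begin{proof}
Take $R'$, $Y$ and $E$ as in Lemma~\ref{l:cover}, and let $\Gamma$ be the Galois group. The group $\Pic^0(E)$ of line bundles of degree zero on every component is smooth of dimension at least $2$. Choose a smooth connected locally closed affine surface $T=\Spec\Lambda$ in it, with universal line bundle $\cP$ on $E\times T$. After shrinking $T$, each $\gamma\in\Gamma$ satisfies either $\gamma^*\cP\cong\cP$, or $\gamma^*\cP_k\not\cong\cP_k$ at every point of $T$.

We first describe the morphisms on $E$. The functor $M\mapsto\cP_M$ is exact. The induced map $\Hom_D(k,k)\to\Hom(\cP_k,\cP_k)$ is bijective. The induced map $\Ext^1_D(k,k)\to H^1(E,\mathcal O_E)$ is injective, since it is the differential of $T\subseteq\Pic^0(E)$. By induction on length and the five lemma,
\[
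\Hom(\cP_M,\cP_N)=\Hom_D(M,N).
\]
A non-zero section of a line bundle in $\Pic^0(E)$ vanishes nowhere, because $E$ is connected and reduced. So $\Hom(\gamma^*\cP_M,\cP_N)=0$ when $\gamma^*\cP_k\not\cong\cP_k$. In either case,
\begin{equation}\label{e:linear}
\text{every morphism $\gamma^*\cP_M\to\cP_N$ is $D$-linear.}
\end{equation}

Coherent sheaves on $E\times T$ have no $H^2$. So, by Grothendieck's existence theorem, $\cP$ extends to a line bundle $\cL$ on $Y\times_{\Spec R}\Spec R_\Lambda$. Put $\cX=H^0(\cL)$. The submodules $H^0(\cL(-jE))$ of the non-zero module $\cX$ have zero intersection. So we can choose $j\geq0$ such that
\[
\cV_1=H^0(\cL(-jE))\qquad\text{and}\qquad\cV_2=H^0(\cL(-(j+1)E))
\]
are different. Their quotient $\cG$ embeds in $H^0(E\times T,\cL(-jE)|_{E\times T})$. It is therefore annihilated by $\m$ and has positive rank over $\Lambda$. By generic flatness of the cohomology modules, all these groups of sections commute with $-\otimes_\Lambda M$ for general $t$.

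Let $\mathcal H$ be a vector bundle on $Y$ that is filtered by line bundles of degree zero on every component of $E$. We claim that each section of $\mathcal H$ over $Y\setminus E$ extends to $Y$. Such a section lies in $H^0(\mathcal H(Z))$ for some exceptional divisor $Z\geq0$. If $Z\neq0$, negative definiteness gives a component $C\leq Z$ with $Z\cdot C<0$. Then $\mathcal H(Z)|_C$ has no non-zero sections, so the section lies in $H^0(\mathcal H(Z-C))$. The claim follows by induction. In particular $\cX_k=H^0(Y\setminus E,\cL_k)$ is reflexive, and hence MCM over $R$.

Now let $\phi\colon\cX_M\to\cX_N$ be $R$-linear. The punctured spectrum $Y\setminus E$ of $R'$ is a $\Gamma$-torsor over that of $R$. Hence
\[
\phi(v)=\sum_{\gamma\in\Gamma}\phi_\gamma(\gamma^*v)
\]
for morphisms $\phi_\gamma\colon\gamma^*\cL_M\to\cL_N$ over $Y\setminus E$. By the claim, these extend to $Y$. Since $E$ is $\Gamma$-stable, $\phi$ carries $(\cV_i)_M$ into $(\cV_i)_N$. The induced map $\cG_M\to\cG_N$ is computed from the restrictions $\phi_\gamma|_E$, so it is $D$-linear by \eqref{e:linear}. Proposition~\ref{p:trace} completes the proof.
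\end{proof}

\end{document}
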